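\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Op}{{\rm Op}}
\newcommand{\tp}{{\rm tp}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{context}[theorem]{Context}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{discussion}[theorem]{Discussion}
\title{Categoricity of first order theories over a predicate,\\ when $\lambda$ is at least $\aleph_\omega$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove in ZFC that a countable first order theory which is categorical over a predicate in one cardinal $\lambda\ge\aleph_\omega$ is categorical over it in every infinite cardinal. By examples of Hart and Shelah, the bound $\aleph_\omega$ is optimal.
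\end{abstract}

\section{Introduction}

Our subject is Morley's theorem over a predicate. As in \cite{Pi}, $T$ is a complete theory with quantifier elimination in a countable relational vocabulary, and $P$ is an infinite unary predicate. The substructure of $M$ with universe $P$ is denoted $P^M$. We call $T$ \emph{$\lambda$-categorical over $P$} if, for models $M,M'$ of $T$ with $|P^M|=\lambda$, every isomorphism $P^M\to P^{M'}$ extends to an isomorphism $M\to M'$.

The notion goes back to Gaifman \cite{Ga}. Hart and Shelah \cite{HS} consider the question whether categoricity over $P$ in one uncountable cardinal implies it in all. For each $k$ they give a theory which is categorical over $P$ in $\aleph_0,\dots,\aleph_k$ but not in every cardinal. This leaves the case $\lambda\ge\aleph_\omega$, which we settle.

\begin{theorem}\label{main}
The following are equivalent.
\begin{itemize}
\item[(A)] $T$ is $\lambda$-categorical over $P$ for some $\lambda\ge\aleph_\omega$.
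\item[(B)] $T$ is $\mu$-categorical over $P$ for every infinite $\mu$.
\item[(C)] $P$ is stably embedded, no model has a proper elementary extension with the same $P$-part, and for every good sequence $M_1,\dots,M_m$ (Definition \ref{good}) the monster model is atomic over $P\cup M_1\cup\dots\cup M_m$.
\end{itemize}
\end{theorem}

The closest earlier work is Pillay--Shelah \cite{PS} and Shelah \cite{Sh234}. The latter studies $n$-dimensional systems of models over $P$, in the manner of \cite{Sh87}, and obtains its non-structure results in forcing extensions. The structure side is continued in \cite{SU}; see \cite{Pi} for a recent survey. As far as I know, no general transfer from a single cardinal has been proved before. The eventual categoricity theorem for abstract elementary classes announced in \cite{OA} addresses a different situation, since here $T$ may have $2^\lambda$ models in every $\lambda$.

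The starting point is an idea of \cite{Sh472}, which continues \cite{KS}. There a square of models is called non-forking if it embeds in a square $(M_0,M_1,\Op(M_0),\Op(M_1))$, where $\Op$ is a limit ultrapower. This needs no stability. Moreover $\Op$ can be iterated along an order, so one bad configuration can be repeated throughout a large model. We do this with ordinary ultrafilters and $n$-dimensional cubes. We then twist the resulting model without changing its $P$-part, and apply $\Op$ once more to reach the cardinal $\lambda$.

Several other ideas are borrowed. The nested filtrations come from Davies \cite{Da}. The support argument in \ref{dense} resembles that of Eklof and Fuchs \cite{EF} for modules. The computation in \ref{corner} is modelled on Moore's proof that simplicial groups are Kan complexes.

Section 1 treats systems of models, and Section 2 contains the constructions. Section 3 derives first local atomicity and then atomicity from categoricity.

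\section{The right systems}

\begin{context}
We work in a sufficiently saturated and resplendent model $\fC$ of $T$, and write $P$ for $P^{\fC}$. Tuples are finite.
\end{context}

\begin{claim}\label{basic}
Suppose $T$ is $\lambda$-categorical over $P$.
\begin{enumerate}
\item (Minimality) If $M\prec M'$ and $P^M=P^{M'}$, then $M=M'$.
\item $P$ is stably embedded: every definable relation on $P$ is definable with parameters from $P$.
\end{enumerate}
\end{claim}

\begin{proof}
1) Otherwise there is a proper such pair with $|M'|=|P^M|=\lambda$. By categoricity, every model with $P$-part $P^M$ has a proper elementary extension with that $P$-part. A chain of length $\lambda^+$ gives such a model of size $\lambda^+$, and it is not isomorphic to $M$.

2) This is the Chang--Makkai argument. Suppose $R=\varphi(a,P)$ is a counterexample, and let $\theta$ be least with $2^\theta>\lambda$. We build a continuous chain $M_\alpha\ni a$ $(\alpha<\theta)$ with $|M_\alpha|=|P^{M_\alpha}|=\lambda$, and automorphisms $g_\eta$ of $P^{M_\alpha}$ for $\eta\in{}^\alpha2$, increasing along branches.

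At a successor step extend each $g_\eta$ to $\fC$, and choose an automorphism $g$ of $\fC$ over $P^{M_\alpha}$ with $gR\ne R$. Let $M_{\alpha+1}$ witness $gR\neq R$ and be closed under these maps and their inverses. The two successors of $g_\eta$ are the restrictions of $g_\eta$ and $g_\eta g$.

In the union $M$, the branches give $2^\theta$ images of $R\cap P^M$ under automorphisms of $P^M$. By categoricity each image is $\varphi(a',P^M)$ for some $a'\in M$. But $|M|=\lambda$.
\end{proof}

\begin{hypothesis}
From now on the conclusions of \ref{basic} hold.
\end{hypothesis}

Let $\Gamma_X$ be the group of automorphisms of $\fC$ fixing $X\cup P$ pointwise, and let $\Gamma=\Gamma_\emptyset$. Write $t\equiv_Xt'$ for equality of types over $X\cup P$. A \emph{$P$-map} is a map $f$ such that $f\cup{\rm id}_P$ is elementary. For $N\prec P$, a set $X$ is \emph{$N$-rational} if for each tuple $t$ from $X$ and each $\varphi$, the set of tuples having the same $\varphi$-type over $P$ as $t$ is definable over $N$. In that case an elementary map on $X\cup N$ which fixes $N$ is a $P$-map.

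\begin{fact}\label{facts}
\begin{enumerate}
\item Every model $M$ is $P^M$-rational, by definitions depending uniformly on $\varphi$. Every $P$-map whose domain has small cardinality extends to an element of $\Gamma$ (see \cite[Appendix]{CH}).
\item If $X$ is $N$-rational and both are countable, then $X$ lies in a countable model with $P$-part $N$ (by omitting types; see \cite[\S1]{Pi}).
\item Definable sets have a finite rank, invariant under automorphisms, such that the sets of rank $0$ are finite, and every infinite definable $E$ is a union of uniformly definable sets $E(c,\pi)$, $\pi\in P^\ell$, of smaller rank \cite[Proposition 2.4]{HHM}.
\end{enumerate}
\end{fact}

In (3) we call $c$ a \emph{frame} for $E$, and the sets $E(c,\pi)$ its \emph{fibres}. The group $\Gamma_c$ preserves each fibre.

\begin{definition}
A set is \emph{split} by a formula if it meets both the formula and its negation. A tuple is \emph{$\varphi$-isolated over $A$} if it satisfies a formula over $A\cup P$ which is split by no $\varphi(x,e)$ with $e$ from $A\cup P$. It is \emph{locally isolated} if this holds for each $\varphi$, and \emph{isolated} if one formula works for all $\varphi$.
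\end{definition}

If $A\cup t$ is $N$-rational, the isolating formulas for $t$ can be taken over $A\cup N$.

\begin{definition}\label{good}
A model $M'$ is \emph{closed} for $(M_1,\dots,M_m)$ if every formula over $M'$ satisfied by tuples $a_i\in M_i$ is satisfied by tuples $a_i'\in M_i\cap M'$. The sequence is \emph{good} if each $M_j$ is closed for $(M_1,\dots,M_{j-1})$. Its members are its \emph{faces}, and their union is its \emph{boundary}.

We write $(L_m)$, respectively $(A_m)$, for the statement that every tuple is locally isolated, respectively isolated, over the boundary of every good sequence of length at most $m$.
\end{definition}

Stable embeddedness gives $(L_0)$. Goodness, closedness, rationality and being a $P$-map are all expressed by first order schemes once the sets and maps involved are named. By a \emph{configuration} we mean a model of $T$ expanded by such names.

\begin{claim}\label{sys}
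Let $(M_1,\dots,M_m)$ be good, with boundary $A$.
\begin{enumerate}
\item Its subsequences are good. If $M'$ is closed for it, then $(M_i\cap M')_i$ is good, and a formula over $M'$ which $\varphi$ does not split over $(A\cap M')\cup P$ is not split by $\varphi$ over $A\cup P$.
\item (Gluing) Assume $(L_{m-1})$. A map on $A$ which is a $P$-map on each face is a $P$-map.
\item Assume $(L_{m-1})$. Let $(M_i')_i$ be good with boundary $A'$, where $M_i\subseteq M'_i$, $M_j'=M_j$ for some $j$, and $M_i'\cap M_j=M_i\cap M_j$ for all $i$. Then the type of $\bigcup_{i\ne j}M_i'$ over $P\cup\bigcup_{i\ne j}M_i$ determines its type over $P\cup A$. A tuple which is $\varphi$-isolated over $A'$ is so over $A$. Under $(A_{m-1})$ the same holds for isolation.
\item Assume $(L_m)$. Let $A\subseteq M$, let $f:A\to M'$ be a $P$-map, and let $P^M\subseteq P^{M'}$. In some elementary extension of any configuration naming these data, $f$ extends to a $P$-map $M\to M'$.
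\end{enumerate}
\end{claim}

\begin{proof}
1) By repeating variables, closedness also preserves membership in several faces at once. This gives goodness of the traces. For the last assertion, apply closedness to the formula saying that $\varphi(x,a,\pi)$ splits the given set for some $\pi$ from $P$.

2) By induction we may assume that the map is the identity on the first $m-1$ faces. A tuple of $M_m$ is locally isolated over their traces on $M_m$. Its image satisfies the same isolating formulas, and by (1) these isolate over the faces themselves.

3) Let $\gamma\in\Gamma$ fix $\bigcup_{i\ne j}M_i$. By (2), its restriction to $\bigcup_{i\ne j}M_i'$ together with ${\rm id}_{M_j}$ is a $P$-map. This is the first assertion. So for $d$ from $\bigcup_{i\neq j}M'_i$, the countably many formulas given by $(L_{m-1})$ determine $\tp(d/A\cup P)$. They still do so in an $\aleph_1$-saturated extension of the configuration. Hence finitely many suffice for each formula, and $d$ is locally isolated over $A$.

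Now suppose $\theta(x,d)$, with further parameters from $A\cup P$, $\varphi$-isolates $t$ over $A'$. Choose $\theta'(y)$ over $A\cup P$, true of $d$, which decides all formulas $\forall x(\theta(x,y)\to\pm\varphi(x,e))$ with $e$ from $A\cup P$. Then $\exists y(\theta\wedge\theta')$ $\varphi$-isolates $t$ over $A$. Under $(A_{m-1})$ the tuple $d$ is isolated over $A$, and isolation is transitive.

4) Suppose $g$ is a partial map from $M$ to $M'$ and $f\cup g$ is a $P$-map. Given $t$ from its domain, $u$ from $M$ and $\varphi$, let $\theta(x,y,d)$ $\varphi$-isolate $(t,u)$ over $A$, with $d$ from $A\cup P^M$. Then $\theta(gt,y,fd)$ has a solution in $M'$. By compactness $g$ extends to all of $M$, with values in an elementary extension of the configuration, so that $f\cup g$ is a $P$-map there. Repeat this $\omega$ times.
\end{proof}

\begin{claim}\label{structure}
If $(A_m)$ holds for all $m$, then $T$ is categorical over $P$ in every cardinal.
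\end{claim}

\begin{proof}
We show by induction on $|M|$, for all $m$, that no elementary extension is needed in \ref{sys}(4). If $M$ is countable, it is atomic over $A\cup P^M$, and we extend $f$ one element at a time. Otherwise take a continuous elementary filtration $M^\xi$ of $(M;M_1,\dots,M_m)$ by smaller structures. Given the extension to $M^\xi$, apply gluing and the induction hypothesis to the good sequence $(M_1\cap M^{\xi+1},\dots,M_m\cap M^{\xi+1},M^\xi)$.

By quantifier elimination, two models with an isomorphism between their $P$-parts can be placed in $\fC$ so that it becomes the identity. The case $m=0$ embeds one in the other over $P$, and the embedding is onto by minimality.
\end{proof}

\section{Some constructions}

In the linear orders below, every point has a neighbourhood, dense and without endpoints, on which membership in the distinguished subsets is constant. The only exceptions are finite orders.

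\begin{definition}
Subsets $I_1,\dots,I_m$ of a linear order are \emph{coherent} if for each $j$, every finite $F\subseteq I_1\cup\dots\cup I_j$ has an order embedding into $I_j$ which fixes $F\cap I_j$ and maps $F\cap I_i$ into $I_i$ for $i<j$.

A \emph{blueprint} is a functor $M$ from linear orders to models of $T$ and elementary embeddings, preserving directed unions and finite intersections. It sends coherent sequences to good ones.

A \emph{pattern} is a linear order $\Lambda$ coloured by $0,\dots,n$, in which every point lies above a point of colour $0$, and colours weakly decrease on each convex set omitting the colour $0$. Its \emph{base} is the set of points of colour $0$. Its \emph{blocks} are the maximal convex sets of one colour. Its $i$-th \emph{face} $\Lambda_i$ $(1\le i\le n)$ is the set of points not of colour $i$. A pattern $\Lambda^+\supseteq\Lambda$ is a \emph{thickening} of $\Lambda$ if each of its blocks meets $\Lambda$.
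\end{definition}

The faces of a pattern are coherent, because points of colour $j$ can be moved just to the left of their block, to points of colour $0$ or of colour greater than $j$. For $1\le k\le n$ put
$$S_k=C_n+B_n+\dots+C_{k+1}+B_{k+1}+C_k+B_k+B_{k-1}+\dots+B_1 .$$
Here all summands are copies of $\Q$, each $C_i$ has colour $0$, and $B_i$ has colour $i$.

\begin{claim}\label{dom}
If $I_1,\dots,I_m$ are coherent, every convex set can be partitioned into finitely many convex sets $Z$, each containing a point which lies in every $I_i$ meeting $Z$.
\end{claim}

\begin{proof}
Use induction on $m$. The traces on $I_m$ are coherent, so partition the intersection of the given set with $I_m$. By coherence, a face meeting the convex hull of a part meets that part. Thus these hulls are as required. The remainder is a finite union of convex sets missing $I_m$, and the induction hypothesis applies to them.
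\end{proof}

\begin{construction}\label{op}
For an ultrafilter $U$ let $\Op_U(X)$ be the ultrapower of $X$. For a finite order $F$ let $\Op_U^F$ be its iterate, with one \emph{slot} for each point of $F$ and the least point outermost. If $(Y_1,\dots,Y_m)$ is good inside $Y$, then by \L o\'s's theorem $(\Op_U^F Y_1,\dots,\Op_U^F Y_m,Y)$ is good.

Fix a good sequence $(M_1,\dots,M_n)$ and a tuple $b$, all inside a model $X_n$. Put $X_{j-1}=X_j\cap M_j$. By goodness, for a regular $U_0$ on a large enough set, there are elementary embeddings
$$\varepsilon_j:X_j\to\Op_{U_0}(X_{j-1})$$
over $X_{j-1}$ which send $M_i\cap X_j$ into $\Op_{U_0}(M_i\cap X_{j-1})$ for $i<j$. Define blueprints, on finite orders and then by directed unions, by
$$\Psi_0(F)=\Op^F_{U_0}(X_0),\qquad \Psi_{k+1}(F)=\Op_{U_{k+1}}^{F^n}\big(\Op_{U_{k+1}}(\Psi_k(F\times\Q))\big).$$
Products are ordered lexicographically, and $U_{k+1}$ is a countably incomplete good ultrafilter on a cardinal $\kappa_{k+1}\ge|\Psi_k(\Q)|$. Its ultrapowers are $\kappa_{k+1}^+$-saturated.

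The map $x\mapsto(x,0)$ embeds $\Psi_k$ in $\Psi_{k+1}$. Let $\Psi=\bigcup_k\Psi_k$. Composing the $\varepsilon_j$, we regard $b$ as a tuple of $\Psi_0(s)$, where $s=\{s_n<\dots<s_1\}$. In patterns we take $s_i\in B_i$.

A \emph{cell} is a model $\Psi_k(F)$ with $F$ finite. From now on, a \emph{small} set is a subset of a cell. Every type over a cell, in at most as many variables as the cell has elements, is realized in a larger cell.
\end{construction}

\begin{claim}\label{psi}
\begin{enumerate}
\item Assume $(L_m)$. Let $I_1,\dots,I_m\subseteq I$ be coherent and $A=\bigcup_i\Psi(I_i)$. For every small $Y\subseteq\Psi(I)$ there is a small $X\subseteq A$ with $\tp(Y/X\cup P)\vdash\tp(Y/A\cup P)$.
\item Let $S$ be a pattern with finitely many blocks. Every small $X\subseteq\Psi(S)$ lies in a small model which is closed for the faces, and is $|X|^+$-saturated with predicates for them. Hence a set of formulas over $X$ in countably many variables, some restricted to given faces, is realized in a small set if it is finitely satisfiable.
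\item Assume $(L_{n-1})$. If $b$ is not $\varphi$-isolated over $\bigcup M_i$, then it is not $\varphi$-isolated over the boundary of $\Psi(S_n)$. Under $(A_{n-1})$, if $b$ is not isolated over $\bigcup M_i$, then it is not isolated over $\bigcup_i\Psi_0(s\setminus\{s_i\})$.
\end{enumerate}
\end{claim}

\begin{proof}
Tuples from $\Psi_{k+1}(I_i)$ are ultralimits of tuples from $\Psi_k(I_i\times\Q)$. Also, a finite subset of $I\times\Q$ can be moved into $I\times\{0\}$, fixing the points already there and preserving faces. Descending one level at a time, we see that $\Psi_k(I)$ and $\Psi_k(I\times\Q)$ are closed for the faces.

1) Let $Y\subseteq\Psi_k(F)$. Partition the intervals of $I\setminus F$ by \ref{dom}, and add the distinguished points to $F$, obtaining $F^+$. Every finite subset of $I\times\Q$ can be moved into $F^+\times\Q$ in the same way. So the small model $\Psi_k(F^+\times\Q)$ is closed. By \ref{sys}(1) and $(L_m)$, its intersection with $A$ will serve as $X$.

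2) Let $X\subseteq\Psi_k(F)$, where $F$ meets every block, and put $Y=\Op_{U_{k+1}}(\Psi_k(F\times\Q))$. For finite $F'\supseteq F$, the model $\Psi_k(F\times\Q)$ is closed for the faces of $\Psi_k(F'\times\Q)$. This passes to the ultrapowers. By \L o\'s's theorem $Y$ is closed for the faces of $\Psi_{k+1}(F')$, and so for those of $\Psi(S)$.

3) Let $F=F_n+\dots+F_1$ be finite, with $s_i\in F_i$. The model $\Op^{F_n}\cdots\Op^{F_{j+1}}(X_j)$ carries a good sequence. Its $i$-th face is obtained by replacing $X_j$ with $M_i\cap X_j$ if $i\le j$, and by omitting $\Op^{F_i}$ if $i>j$. Applying $\varepsilon_j$ in the slot $s_j$ passes from $j$ to $j-1$, and changes neither the $j$-th face nor the traces on it. So by \ref{sys}(3), the failure of isolation or of $\varphi$-isolation passes to $\Psi_0(F)$. This proves the second assertion. Points of $C_n$ give elementary extensions of this configuration, so $b$ is not $\varphi$-isolated in $\Psi_0(S_n)$.

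Suppose the same holds in $\Psi_k(S_n)$. Then it holds in the model $Y$ of (2), for $F\supseteq s$. Let $\theta(b,d)$ hold, where $d$ comes from the faces and the $P$-part of $\Psi_{k+1}(F)$. Then $d$ is an ultralimit of at most $\kappa_{k+1}$ corresponding tuples $d_\alpha$ of $Y$, each satisfying $\theta(b,d_\alpha)$. Every finite intersection of the sets $\theta(x,d_\alpha)$ is split by $\varphi$. By saturation of $Y$, one instance of $\varphi$ splits them all, and so it splits $\theta(x,d)$.
\end{proof}

\begin{claim}\label{corner}
Let $M$ be a blueprint and $\Lambda^+$ a thickening of $\Lambda$. Assume $(L_{n-1})$ if the bases are equal, and $(L_n)$ otherwise. Let $A,A^+$ be the boundaries and $N,N^+$ the $P$-parts of $M(\Lambda),M(\Lambda^+)$.
\begin{enumerate}
\item If $A\cup t$ is $N$-rational, then $\tp(t/A\cup P)\vdash\tp(t/A^+\cup P)$.
\item Let $\sigma_i$ $(1\le i\le n)$ be an automorphism of the pair of patterns which moves only points of colour $i$. For $c\in M(\Lambda)$, let $\bar c$ list the \emph{corners} $\sigma^vc=\sigma_1^{v_1}\cdots\sigma_n^{v_n}c$ for $0\ne v\in\{0,1\}^n$. Suppose that $A\cup\bar c\cup t$ and $A\cup\bar c\cup t'$ are $N$-rational. Let $h,h'$ be $P$-maps from these two sets into $M(\Lambda^+)$, sending each face into the corresponding face, with $h(\bar ct)=h'(\bar ct')$. Then $\gamma t\equiv_At'$ for some $\gamma\in\Gamma_c$.
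\end{enumerate}
\end{claim}

\begin{proof}
We thicken one colour $i$ at a time. At each step the old model is closed for the new faces, and for $i\neq0$ the $i$-th face does not change.

1) Let $a$ come from the $i$-th face; if $i=0$, let $a$ be empty. The tuple $(t,a)$ is locally isolated over the old faces other than the $i$-th, by formulas over the old model. By \ref{sys}(1) these formulas isolate over the new faces as well. They have solutions in the old model, so rationality persists and we can continue. Only first order properties of the configuration were used, so (1) also holds in its elementary extensions.

2) We first extend $h\restriction A$ to $A^+$, passing to elementary extensions of the whole configuration as needed. For $u\subsetneq\{1,\dots,n\}$ let $M_u$ be the model on the points with colours in $u\cup\{0\}$. At step $i$, treat the sets $u$ for which $M_u$ grows in order of size. The map is already defined on the good sequence
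$$(M^{\rm new}_{u\setminus\{j\}})_{j\in u\setminus\{i\}},\quad M_u^{\rm old},$$
whose boundary is exactly the intersection of $M_u^{\rm new}$ with the current domain. Its length is at most $n-1$, or at most $n$ if $i=0$. So \ref{sys}(2) and (4) extend the map to $M_u^{\rm new}$, with values in $M_u^+$.

The result $g$ is a $P$-map on $A^+$ by gluing. It maps each face onto itself by minimality. Extend $h'\restriction A$ to $g'$ in the same way, and put $f=g'^{-1}g$. By (1), $f$ carries $\tp(\bar ct/A^+\cup P)$ to $\tp(\bar ct'/A^+\cup P)$. Thus $f$ fixes $\sigma^vp$ for all $v\ne0$, where $p=\tp(c/A^+\cup N^+)$. If $fp=p$, then $f$ extends to the required $\gamma\in\Gamma_c$.

We prove the following by downward induction on $j$. Let $f$ be a $P$-map which maps each face onto itself and is the identity on faces $1,\dots,j$. If $f$ fixes $\sigma^vp$ for every nonzero $v$ supported above $j$, then $fp=p$. This is trivial for $j=n$. For $j<n$ put $f'=\sigma_{j+1}^{-1}f\sigma_{j+1}$. It agrees with $f$ on faces $1,\dots,j+1$, since $\sigma_{j+1}$ is the identity on face $j+1$. It fixes $\sigma^vp$ for every $v$ supported above $j+1$, including $v=0$. By induction $f'^{-1}f$ fixes $p$, and hence so does $f$.
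\end{proof}

For the rest of this section, assume $n\ge1$ and $(L_{n-1})$. We shall twist $\Psi(\omega_n\times\Q)$ using only maps which survive a later application of $\Op$.

\begin{definition}
Fix a countable $\fM\prec H(\chi)$ containing the data of \ref{op}. An element of a cell, or a $P$-map from a cell into a larger one, is \emph{admissible} if it belongs to $\fM$ once the finite index order is identified with an integer. A map on a union of cells is admissible if its restriction to each of them is.

Write $\Psi[K]=\Psi(K\times\Q)$. A \emph{copy} of $\Psi[K]$ is its image under a specified element of $\Gamma$, along which we transport cells and admissibility. A \emph{limit copy} is the union of a chain of copies with admissible inclusions. Its cells are those of its members, and its index set is the union of theirs.
\end{definition}

By saturation and the elementarity of $\fM$, we have:
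\begin{itemize}
\item[$(*)$] An admissible $P$-map on finitely many cells and admissible tuples extends admissibly to any larger cell whose indices belong to the index order of the target.
\end{itemize}

\begin{claim}\label{prime}
Let $K\subseteq\omega_n$, $|K|\le\aleph_k$ and $m+k<n$. Let $J_j\prec(K,<,J_1,\dots,J_{j-1})$ for $1\le j\le m$. Let $M'$ be a limit copy whose index set contains $K$. Every admissible $P$-map $f:\bigcup_j\Psi[J_j]\to M'$ extends to an admissible $P$-map on $\Psi[K]$. If the index set is $K$, the extension is onto and has an admissible inverse.
\end{claim}

\begin{proof}
The sets $J_j\times\Q$ are coherent by elementarity. If $k=0$, exhaust $\Psi[K]$ by increasing cells $Y_l$. For each $Y_l$ take a finite union of cells $X_l$ as in \ref{psi}(1). Use $(*)$ to extend the map from $X_l\cup Y_{l-1}$ to $X_l\cup Y_l$. By the choice of $X_l$, its union with $f$ is still a $P$-map. For $k>0$, filter $K$ as in \ref{structure}; this replaces $(m,k)$ by $(m+1,k-1)$.

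For the last assertion, suppose that a cell $Y$ of $M'$ lies in the image of no cell. Take a fine ultrafilter on the directed set of cells of $\Psi[K]$, and on each side form the union of the ultrapowers of the cells. We get an elementary embedding which is onto on $P$ but misses an element of the ultrapower of $Y$. This contradicts minimality. So on each cell the inverse is obtained from admissible maps by inversion and composition, and is admissible.
\end{proof}

\begin{construction}\label{tree}
We define a tree of height $n$. A node of level $i$ consists of sets $K_i,J_1,\dots,J_i$, and the root is $K_0=\omega_n$. Put $W_i=\omega_n\cap J_1\cap\dots\cap J_i$. At a node of level $i<n$, choose a continuous elementary filtration $K(\xi)$ $(\xi<\omega_{n-i})$ of $K_i$, with its order and the traces of $J_1,\dots,J_i$, by sets of size $\aleph_{n-i-1}$. For each $e\in K(\xi)\cup\{\omega_n\}$, we require $K(\xi+1)$ to contain the least $y\in W_i\cap e$ with $W_i\cap K(\xi)\cap[y,e)=\emptyset$, if there is one. The $\xi$-th child has $J_{i+1}=K(\xi)$ and $K_{i+1}=K(\xi+1)$.

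Let $\lambda>\aleph_n$. Let $\fN_1\in\dots\in\fN_n$ be elementary submodels of a large $H(\chi')$ containing $\lambda$ and the tree, with $\fN_i\in\fN_j$ for $i<j$ and $|\fN_i|=\aleph_{n-i}$. Suppose $\xi_i=\fN_i\cap\omega_{n-i+1}$ is an ordinal of cofinality $\omega_{n-i}$. The leaf $(\xi_1,\dots,\xi_n)$ is then called \emph{relevant}. It satisfies $J_i=\fN_i\cap K_{i-1}$.

Put $V_i=\lambda\cap\fN_1\cap\dots\cap\fN_i$, and give the points of $V_n$ colour $0$. For any other $x<\lambda$, let $e(x)$ be the next point of $V_n\cup\{\lambda\}$. The colour of $x$ is the least $i$ with $V_i\cap[x,e(x))=\emptyset$. This makes $\lambda\times\Q$ a pattern. Since $\omega_n\in V_n$ and $V_i\cap\omega_n=W_i$, the colouring below $\omega_n$ depends only on the leaf. Let $T(e,i)$ be the set of $x$ of colour $i$ with $e(x)=e$.
\begin{itemize}
\item[(a)] No $x\in\fN_i$ has colour $i$. Otherwise $\min(V_{i-1}\setminus x)$ would lie in $V_i\cap[x,e(x))$.
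\item[(b)] Each nonempty $T(e,i)$ meets $V_{i-1}$. Call the least common point its \emph{representative}. It lies in $\fN_j$ for $j<i$, and for $j>i$ because it is definable from $e,V_{i-1},V_i$. If it is below $\omega_n$, it lies in $K_i$ by our requirement, and hence in $K_n$.
\item[(c)] $T(\omega_{n-i+1},i)$ contains $\xi_i$. Also $T(\omega_n,i)\ne\emptyset$. Indeed, by induction $W_i$ is an increasing union of length $\xi_i$ of bounded subsets of itself. So it has cofinality $\omega_{n-i}$, and it is bounded in $W_{i-1}$.
\end{itemize}
Fix $k$. The base $W_n$, together with the representatives of $T(\omega_{n-i+1},i)$ for $i>k$ and of $T(\omega_n,i)$ for $i\le k$, gives a copy of $S_k$ inside $K_n\times\Q$. Given a bounded interval $C^*\subseteq C_n$ with irrational ends, we can identify $S_k$ with this copy so that $C^*=\{1\}\times\Q$.
\end{construction}

\begin{construction}\label{flat}
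Fix a nonprincipal $U\in\fM$ on $\omega$. For a cell $Y$ and a linear order $X$, let $Y^\flat(X)$ be the union, over finite $G\subseteq X$, of the admissible parts of $\Op_U^G(Y)$. This operation is functorial for admissible maps and commutes with taking $P$-parts. So it extends to limit copies. Write $M^\flat(I+X)=\Psi(I)^\flat(X)$. This is a blueprint for orders with a distinguished cut. When $X$ begins with a base interval, none of the embeddings used for coherence, or for thickenings with the same base, crosses the cut. Thus \ref{corner} applies to $M^\flat$.
\end{construction}

A sequence of tuples \emph{converges} over $A$ if for each small $X\subseteq A$ its type over $X\cup P$ is eventually constant. By \L o\'s's theorem, a convergent sequence of admissible tuples also has a limit type over the boundary enlarged as in \ref{flat}.

\begin{theorem}\label{absorb}
Let $T$ be $\lambda$-categorical over $P$, with $\lambda>\aleph_n$. Fix $k$ and $C^*$. Suppose that to each countable pattern $\Lambda^0\supseteq S_k$ with the same base we assign a sequence of admissible tuples of $\Psi(\Lambda^0)$, converging over its boundary. Then for one such $\Lambda^0$ there are:
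\begin{itemize}
\item a pattern $\Lambda=\Lambda'+X$ with $S_k\subseteq\Lambda'\subseteq\Lambda^0$;
\item a thickening $\Lambda^+$ with the same base, in which $C^*$ and the $B_i$ are convex;
\item a tuple $t$ realizing the limit type over the boundary $A^\flat$ of $M^\flat(\Lambda)$;
\item a $P$-map $h:A^\flat\cup t\to M^\flat(\Lambda^+)$ sending each face into the corresponding face.
\end{itemize}
\end{theorem}

\begin{proof}
A \emph{lift} at a node is a limit copy with index set $K_i$ which contains the faces $\Psi[J_j\cap K_i]$, $j\le i$, with admissible inclusions. We construct lifts from the leaves towards the root. By \ref{prime} with $m=0$, a limit copy with fewer than $\aleph_n$ indices is a copy.

At a relevant leaf put $\Lambda^0=K_n\times\Q$, and let $(t_j)$ be the assigned sequence. By (a), the boundary of $\Psi(\Lambda^0)$ contains the faces of the leaf. Exhaust it by increasing finite unions of cells $X_j$. Passing to a subsequence, we may assume $t_l\equiv_{X_j}t_j$ for $l\ge j$. By $(*)$ there is an admissible $P$-map $u:\bigcup X_j\to\Psi(\Lambda^0)$ with $(t_0,uX_j)\equiv_\emptyset(t_j,X_j)$ for all $j$. Extend $u$ to $\gamma\in\Gamma$. Then $\gamma^{-1}\Psi(\Lambda^0)$ is a lift, and its tuple $t=\gamma^{-1}t_0$ realizes the limit type. At the other leaves use $\Psi[K_n]$.

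At an inner node we build a continuous chain of copies $M'_\xi$ of $\Psi[K(\xi)]$, each containing the traces of the faces. Start with $\Psi[K(0)]$. By \ref{prime}, there is an admissible isomorphism $\Psi[K(\xi)]\to M'_\xi$ over those traces, with admissible inverse. By gluing it extends to some $e_\xi\in\Gamma$ fixing the faces of the node. Let $M'_{\xi+1}$ be the image under $e_\xi$ of the lift at the $\xi$-th child. The union of the chain is a lift.

Apply \ref{flat}, with the order $(\lambda\setminus\omega_n)\times\Q$, to the lift at the root. The resulting model has the same $P$-part as $M^\flat(\lambda\times\Q)$, and that $P$-part has size $\lambda$. So there is an isomorphism $f$ from it onto $M^\flat(\lambda\times\Q)$ over $P$.

Choose the $\fN_i$ to contain $f$ and the whole construction. Let $K$ consist of $V_n$ and all representatives. Put $\Lambda=K\times\Q$ and $\Lambda^+=\lambda\times\Q$. Let $h$ be induced by $f\circ e_{\xi_1}\circ\dots\circ e_{\xi_n}$, along the branch given by the $\fN_i$. It is defined on $A^\flat\cup t$ by (b).

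Let $a\in M^\flat(\Lambda_i)$. Its indices lie in $\fN_i$ by (b). The maps $e_{\xi_j}$ with $j>i$ fix it. The map $e_{\xi_i}$ sends it into $(M'_\xi)^\flat(G)$ for some $\xi<\xi_i$ and finite $G\in\fN_i$. This set belongs to $\fN_i$ and has size at most $\aleph_{n-i}$, so it is contained in $\fN_i$. The remaining maps, restricted to the lifts, belong to $\fN_i$. Hence $h(a)\in\fN_i$, and by (a) it lies in $M^\flat(\Lambda^+_i)$.
\end{proof}

\section{Categoricity in every cardinal}

\begin{hypothesis}
$T$ is $\lambda$-categorical over $P$, and $\lambda\ge\aleph_\omega$.
\end{hypothesis}

Through \ref{local} we assume $n\ge1$ and $(L_{n-1})$, and let $\Psi$ be as in \ref{op}. In each use of \ref{absorb}, we choose $\fM$ to contain the objects already fixed.

\begin{definition}
Fix one of the patterns $S_k$, and let $A$ and $N$ be the boundary and $P$-part of $\Psi(S_k)$. A \emph{neighbourhood} is an orbit $D=\Gamma_Xt$, where $t\in\Psi(S_k)$ and $X\subseteq A$ is small. It is defined by a partial type over a small subset of $A\cup N$.

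We call $D$ \emph{tight} if for each $\varphi$ there are a finite part $\theta$ of this type and $r<\omega$ such that, for every $a$ from $A$, the tuples $(x,a)$ with $\theta(x)$ have at most $r$ $\varphi$-types over $P$.
\end{definition}

If $D$ is not tight, then by \ref{psi}(2) there are $\varphi$ and a single $a$ for which $D\times\{a\}$ has infinitely many $\varphi$-types over $P$. If $D$ is tight and $x\in D$, then $A\cup x$ is $N$-rational, because each of the finitely many $\varphi$-types is represented in $\Psi(S_k)$.

\begin{claim}\label{dense}
For each $S_k$, every neighbourhood contains a tight neighbourhood.
\end{claim}

\begin{proof}
Suppose $D_0$ contains none. We choose decreasing neighbourhoods $D_j=\Gamma_{X_j}b_j$, so that every small subset of $A$ lies in some $X_j$.

Given $D_j$, choose $a_j$ from $A$, a formula $\varphi_j$, and $x_l\in D_j$ $(l<\omega)$ such that the $(x_l,a_j)$ have distinct $\varphi_j$-types over $P$. We can take all these, and the parameters of $D_j$, in a cell $\Psi_{k_j}(F)$ with $s\subseteq F$ and $k_j>k_{j-1}$. Let $b_{j+1}\in\Psi_{k_j+1}(F)$ be a nonprincipal ultralimit of the $x_l$ in the slot $(s_1,\dots,s_n)\in F^n$. Then $b_{j+1}\in D_j$. Put $a_j$ into $X_{j+1}$.

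Let $\Lambda^0\supseteq S_k$ be a countable pattern with the same base. Add its points one colour at a time, using \ref{psi}(1) and \ref{sys}(3). It follows that for each small subset $Y$ of its boundary, $\tp(Y/A\cup P)$ is determined over a small subset of $A$. Exhaust that boundary by increasing finite unions of cells $Y_j$. After passing to a subsequence, $X_j$ serves for $Y_j$.

We find admissible $t_j$ with $t_j\equiv_{X_j}b_j$ and $t_{j+1}\equiv_{X_jY_j}t_j$. Given $t_j$, take $\gamma\in\Gamma_{X_j}$ with $\gamma t_j=b_{j+1}$. Then take $\delta\in\Gamma_A$ such that $\delta\gamma$ fixes $Y_j$. The tuple $\delta b_{j+1}$ satisfies the requirements on $t_{j+1}$. They form a type over a cell, so an admissible tuple satisfies them too.

Apply \ref{absorb} to these sequences. Choose $j$ so large that $h(t)$ comes from level $\Psi_{k_j}$. The tuples $(ht,ha_j)$ and $(b_{j+1},a_j)$ have the same $\varphi_j$-type over $P$, and this is expressed by one formula. Apply \L o\'s's theorem to the slots of \ref{flat} and to the levels above $k_j+1$. In some coloured extension $I$ of $S_k$, we obtain $(t',a')$ of that same $\varphi_j$-type, with $t'\in\Psi_{k_j}(I)$ and $a'$ from the faces of $\Psi_{k_j+1}(I)$.

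No face contains all of $s_1,\dots,s_n$. So neither $t'$ nor $a'$ involves the slot in which $b_{j+1}$ was defined. Duplicate that slot. Both resulting copies of $(b_{j+1},a_j)$ have the $\varphi_j$-type of $(t',a')$ over $P$. But their $\varphi_j$-types differ, by the choice of the $x_l$.
\end{proof}

\begin{claim}\label{junction}
If $D$ is tight for $S_k$ and $k\ge2$, then $D$ is tight for $S_{k-1}$.
\end{claim}

\begin{proof}
Recall that $S_{k-1}$ is obtained by inserting $C_{k-1}$ after $B_k$. Let $D=\Gamma_Xt$, and let $X^k$ be the part of $X$ in face $k$. Suppose $D\times\{(d,d^k)\}$ has infinitely many $\varphi$-types over $P$, where $d^k$ comes from face $k$ of $\Psi(S_{k-1})$ and $d$ from the other faces. Let $F$ be a finite support of all these data.

Recolour $S_{k-1}$ by giving $B_k$ colour $0$ and $C_{k-1}$ colour $k$. The new pattern $R$ is isomorphic to $S_k$. Its $k$-th face is the set $S_k$, and its other faces are unchanged. Apply \ref{psi}(1) to $d^k\cup X^k$ and these other faces, and then apply \ref{dense} in $R$. We get a neighbourhood $D'=\Gamma_{X'}d'$, tight for $R$, such that $d'$ is conjugate to $d^k$ over $P$, $X^k$ and the other faces.

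Let $\tau$ be an order automorphism supported on $B_k$, which moves $F\cap B_k$ above the support of $X'$ in $B_k$. It fixes $d^k$ and $X^k$. By the choice of $d'$, the set $\tau D\times\{(\tau d,d')\}$ has infinitely many $\varphi$-types over $P$. By compactness it has unboundedly many.

Cut $B_k$ at an irrational point between the support of $X'$ and $\tau F$. Let $R''$ be $S_k$ with the lower part recoloured $0$. Let $R'$ be the thickening of $R''$ obtained by adding $C_{k-1}$ with colour $k$. Then $Y=X'\cup\tau d$ lies in the boundary for $R'$. Also $\tau D$ is tight for $R''$, since some isomorphism $S_k\to R''$ agrees with $\tau$ on $F\cap S_k$. By \ref{corner}(1), the type of any $x\in\tau D$ over $Y\cup P$ is determined by formulas over $\Psi(R'')$. In particular there are only boundedly many such types.

Let $\theta,r$ witness the tightness of $D'$ for $\varphi$, now read as a formula in the variable of $d'$. Choose $x_0,\dots,x_r\in\tau D$ of the same type over $Y\cup P$, with the $(x_l,\tau d,d')$ of distinct $\varphi$-types over $P$. Move each $x_l$ to $x_0$ by an element of $\Gamma_Y$. This shows that the tuples $(x_0,\tau d,y)$ with $\theta(y)$ have more than $r$ $\varphi$-types over $P$.

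This property of $x_0$ is a formula over $Y\cup P$. By compactness it follows from a consistent formula over $\Psi(R'')$. So it holds of a tuple in $\Psi(R'')=\Psi(S_k)$, which is a face for $R$. This contradicts the choice of $r$.
\end{proof}

\begin{claim}\label{ladder}
Let $D$ be tight for $S_1$. For each formula $\psi$ there is a finite bound on the length of \emph{$\psi$-ladders} in $D$: sequences $x_l\in D$ and $e_l$ from $A\cup N$ such that $\psi(x_l,e_{l'})$ holds exactly when $l'<l$.
\end{claim}

\begin{proof}
Otherwise let $E$ be definable over $\Psi(S_1)$, of least rank such that $D\cap E$ has arbitrarily long ladders. Then $E$ is infinite; choose a frame $c\in\Psi(S_1)$. By \ref{psi}(2), some cell $\Psi_k(F)$ contains an infinite ladder in $D\cap E$ and all the parameters mentioned. We may assume that $F$ meets each $B_i$.

Choose $C^*$ disjoint from $F$. For $y\in C^*$, let $(x(y),e(y))$ be a fixed nonprincipal ultralimit of the ladder, taken in the slot $(y,\dots,y)$ of level $k+1$. Then $x(y)\in D\cap E$ and $e(y)$ comes from $A\cup N$. For $y\neq y'$, the formula $\psi(x(y),e(y'))$ holds exactly when $y'<y$.

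Let $\sigma_i$ be an automorphism supported on $B_i$ which moves $F\cap B_i$ below its least point. Let $\bar c$ list the corners of $c$. Let $y_j$ increase to an irrational cut $y^*$ of $C^*$.

We check that $(\bar c,x(y_j))$ converges over the boundary of any $\Psi(\Lambda^0)$ as in \ref{absorb}. Let $a$ come from that boundary. Embed the support of $(\bar c,a)$ in $S_1$ over $F$ as follows. Points in the block containing $B_i$ which are at least $\min(F\cap B_i)$ go into $B_i$, and all other points go into the base. This carries $a$ and every corner into $A$. So $D$ has finitely many $\varphi$-types over $\bar c\cup a\cup P$, for each $\varphi$. On an interval missing the support of $a$, the $x(y)$ are indiscernible over $\bar c\cup a$. Hence they have the same type over $\bar c\cup a\cup P$, as required.

Apply \ref{absorb}. We may take the limit tuple to be $(\bar c,x)$, with $x\in E$. Together with $A^\flat$ it is rational over the $P$-part of $M^\flat(\Lambda)$, being a limit of tuples of that model. Let $\tau$ be an automorphism supported on $C^*$ which fixes the support of $h(\bar cx)$, and extend its action to $\fC$. Then \ref{corner}(2) applies to $h$ and $h'=\tau h\tau^{-1}$. So a fixed fibre $E(c,\pi)$ containing $x$ realizes $\tp(\tau x/A^\flat\cup P)$, for every such $\tau$.

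This type contains every admissible finite part $\theta$ of the type defining $D$. It contains $\psi(\cdot,e(y))$ exactly for $y<\tau y^*$, and $\tau y^*$ takes infinitely many values. Hence, for each admissible $\theta$ and each $r$, some fibre meets $\theta$ in a set with a ladder of length $r$. By elementarity of $\fM$, this holds for all finite parts $\theta$. By \ref{psi}(2) there is $\pi'\in N$ such that $D\cap E(c,\pi')$ has an infinite ladder. This contradicts the choice of $E$.
\end{proof}

\begin{theorem}\label{local}
$(L_n)$ holds for every $n$.
\end{theorem}

\begin{proof}
Take $n$ least such that it fails, and build $\Psi$ from a counterexample $b$. Work in $M=\Psi(S_n)$. Call a tuple of $M$ \emph{settled} if its type over $A\cup P$ is determined over $X\cup P$ for some small $X\subseteq A$. A settled tuple is locally isolated. Indeed, if every finite part of its type over $X\cup P$ were split by $\varphi$, then \ref{psi}(2) would give one instance splitting the whole type. So by \ref{psi}(3), $b$ is not settled.

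\emph{Every neighbourhood contains a settled tuple.} By \ref{dense} it contains a tight one, $D$. By \ref{junction} and \ref{ladder}, ladders in $D$ are bounded for each formula. Hence so are the heights of binary splitting trees \cite[Lemma 6.7.9]{Ho}. Take $Y$ as in \ref{psi}(2), saturated over the parameters of $D$. For each formula $\psi$ in turn, intersect $D$ with finitely many formulas over $Y\cap(A\cup N)$, keeping it nonempty, until no instance of $\psi$ over that set splits it. Since $Y$ is closed and saturated, no instance over $A\cup P$ splits it either. A tuple of $Y$ in the final intersection is settled.

\emph{Every tuple of $M$ is settled.} We show, by induction on the rank of $E$, that if $c$ is settled, $E$ is definable over $c\cup N$, and $x\in E(M)$, then $(c,x)$ is settled. If $E$ is finite, finitely many further parameters from $A$ suffice. Otherwise take a frame $c'\in M$, and let $X$ settle $c$. The neighbourhood $\Gamma_X(c,c')$ contains a tuple $(c_1,c_1')$ settled by some $X_1\supseteq X$. Since $c_1\equiv_Ac$, there is $c''\in M$ with $(c,c'')\equiv_{X_1}(c_1,c_1')$. Then $(c,c'')$ is settled, and $c''$ is again a frame for $E$. The tuple $x$ lies in a fibre $E(c'',\pi)$ with $\pi$ from $N$, so the induction hypothesis applies.

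Taking $c$ empty, we find that $b$ is settled, a contradiction.
\end{proof}

With gluing available in all dimensions, twisted models of size $\lambda$ can now be built directly.

\begin{theorem}\label{atomic}
$(A_n)$ holds for every $n$.
\end{theorem}

\begin{proof}
Take $n\ge0$ least such that it fails, and build $\Psi$ from a counterexample $b$. Put $S=C_n+B_n+\dots+C_1+B_1+C_0$.

\emph{Step 1: many types.} By \ref{psi}(3), $b$ is not isolated over $\partial=\bigcup_i\Psi_0(s\setminus\{s_i\})$. Let $\gamma\in\Gamma_\partial$. Consider the map which is $\gamma$ on $\Psi_0(s)$, and the identity on $\Psi_0(F)$ for finite $F\not\supseteq s$. For each finite $F$, the models $\Psi_0(F\setminus\{y\})$ form a good sequence when $y\in F$ is listed in decreasing order. So by gluing and induction on $|F|$, this map extends to a $P$-map on $\Psi_0(S)$. Thus $\tp(b/\partial\cup P)$ determines the type of $b$ over $P$ and the boundary of $\Psi_0(S)$. By compactness, $b$ is not isolated over that boundary.

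Identify $\Psi_0(S)$ with the small closed submodel $\Psi_0(F\times\Q)$ of $\Psi(S)$, where $F$ meets every block. Take a countable elementary substructure $Y_0\ni b$, with the faces named. Let $A_0$ be its boundary and $N_0$ its $P$-part. If isolated types were dense over $A_0\cup N_0$, then $Y_0$ would contain an elementary submodel atomic over this set. By minimality that submodel would be $Y_0$, which is impossible.

So some consistent formula over $A_0\cup N_0$ belongs to no isolated type. Build a perfect tree of formulas below it. Along the tree decide, with parameters from $N_0$, the $\varphi$-type of $(x,a)$ over $P$ for each $\varphi$ and each $a$ from $A_0$. This gives an uncountable set $\mathcal Q$ of complete types over $A_0\cup P$, whose realizations are $N_0$-rational together with $A_0$. By \ref{local} and \ref{sys}(1), each has a unique extension to any good boundary for which $Y_0$ is closed with trace $A_0$. That extension is again rational.

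Choose a definable $E$ of least rank which realizes uncountably many types in $\mathcal Q$, and let $c$ be a frame for it. After applying an automorphism over $Y_0$, we may assume $c\in\Psi(S)$. Take $\fM\ni c,Y_0$, and let $M$ be the blueprint consisting of the admissible elements of $\Psi$. It takes countable orders to countable models.

\emph{Step 2: twisting.} Fix $q\in\mathcal Q$. Form an order $I$ from $S$ by replacing each $B_i$ with $\lambda\times2\times\Q$, and adding $\lambda\times\Q$ at the right end. Call the new copies of $\Q$ \emph{pieces}. For a finite set $F$ of pieces, let $M[F]$ be the model on those pieces together with all the $C_i$. The models $M[F\setminus\{y\}]$, with $y\in F$ listed from right to left, form a good sequence. Call $F$ \emph{special} if it consists of one piece $(\alpha_i,0)$ for each $i$, $1\le i\le n$. In that case $M[F]$ is a translate of $M(S)$.

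We choose countable models $M'[F]$, increasing with $F$, with the same $P$-parts as the $M[F]$. If $F$ has no special subset, put $M'[F]=M[F]$. If $F$ is special, use \ref{facts}(2) to make $M'[F]$ contain the boundary and a realization of the translate of $q$.

For any other $F$, by \ref{facts}(2) we need only show that $\bigcup_{F'\subsetneq F}M'[F']$ is rational over $P^{M[F]}$. In an elementary extension of this finite configuration, \ref{sys}(2) and (4) give compatible $P$-maps $M[F']\to M'[F']$, by induction on $|F'|$. They are onto by minimality, and their union is a $P$-map by gluing. So rationality holds in the extension, and hence in the original configuration.

The model $\bigcup_FM'[F]$ has the same $P$-part as $M(I)$, of size $\lambda$. Let $f$ be an isomorphism from it onto $M(I)$ over $P$.

\emph{Step 3: the contradiction.} For $\bar\alpha\in\lambda^n$, the $C_i$ and the pieces $(\alpha_i,0),(\alpha_i,1)$ form a copy of a fixed pattern $\Lambda$, namely $S$ with each $B_i$ doubled. Its $i$-th face is untwisted, is countable, and does not depend on $\alpha_i$. By Kuratowski's free set theorem, we can choose $\bar\alpha$ so that for each $i$ the image of that face under $f$ involves neither of the two pieces of colour $i$.

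Let $\Lambda^+$ be the countable thickening of $\Lambda$ which adds a copy of $\Q$ at both ends of each $C_i$. Any countable subset of $I$ containing our copy of $\Lambda$ embeds in $\Lambda^+$ over $\Lambda$. Let $\sigma_i$ move the part of the support of $c$ in $B_i$ into the second copy of $B_i$. Every corner of $c$ then lies in an untwisted $M[F]$.

Thus we obtain a realization $x_q$ of $q$ and a $P$-map
$$h_q:A\cup\bar c\cup x_q\to M(\Lambda^+)$$
which preserves faces, where $A$ is the boundary of $M(\Lambda)$. Its domain is rational over the $P$-part of $M(\Lambda)$. If the second copies of the $B_i$ are recoloured $0$, then $A\cup\bar c$ lies in the boundary, and $Y_0$ is closed for it. So $q$ extends uniquely over $A\cup\bar c\cup P$. We may therefore take $x_q\in E$ whenever $E$ realizes $q$.

Since $M(\Lambda^+)$ is countable, $h_q(\bar cx_q)$ is constant on an uncountable set of such $q$. By \ref{corner}(2), one $\Gamma_c$-orbit in $E$ realizes all of these types. That orbit lies in a single fibre, which has smaller rank than $E$. This contradicts the choice of $E$.
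\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(A) implies (C) by \ref{basic} and \ref{atomic}. (C) implies (B) by \ref{structure}. Trivially (B) implies (A).
\end{proof}

\begin{discussion}
1) \emph{From $\aleph_\omega$ upward.} A countable theory is categorical over $P$ either in every infinite cardinal, or in no cardinal $\ge\aleph_\omega$. By \cite{HS}, this is false with any $\aleph_k$ in place of $\aleph_\omega$.

2) \emph{Below $\aleph_\omega$.} We have not determined which sets of cardinals below $\aleph_\omega$ occur as the spectrum. The proof of \ref{atomic}, even for a single $n$, uses $(L_m)$ for every $m$.

3) \emph{Uncountable vocabularies.} Countability is used for omitting types, for the rank in \ref{facts}, and in the last step of \ref{atomic}. We make no claim about uncountable theories.
\end{discussion}

\end{document}
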